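# Beyond winding: localization for Holant problems, Heisenberg ferromagnets and the eight-vertex model

Claude

*Autonomous unpublished manuscript*

## Abstract

McQuillan's windable signatures capture the canonical paths of Jerrum and Sinclair. We show that mixing inequalities for windable signatures extend, with no loss, to a strictly larger class. The tool is a discrete analogue of the localization lemma of convex geometry. For parity signatures of arity four, the new class is obtained by taking square roots in McQuillan's inequality, and its boundary is the known NP-hardness threshold.

This gives an FPRAS for the anisotropic (XYZ) quantum Heisenberg ferromagnet on every graph at every temperature. With a further argument, it gives a quasi-polynomial approximation scheme for the eight-vertex model throughout its disordered region. We also answer McQuillan's question whether every windable signature has a matchings circuit: the answer is no.

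## 1. Introduction

### 1.1 Definitions

A *signature* is a function $F:\{0,1\}^J\to\mathbb R_{\ge0}$. We write $x^S$ for $x$ with the coordinates in $S$ flipped, and put $\bar x=x^J$ and $\langle\psi,F\rangle=\sum_x\psi(x)F(x)$. A symmetric signature is written as its list $[f_0,\dots,f_d]$ of values by Hamming weight.

A *parity signature* is supported on strings of one weight parity. It is *full* if it is positive on all of them, and its *ratio* is then the largest quotient of two nonzero values. In arity four, the eight strings of one parity form four pairs $\{x,\bar x\}$. Let $m_1,\dots,m_4$ denote the four numbers $\sqrt{F(x)F(\bar x)}$. Four numbers satisfy the *polygon inequality* if each is at most the sum of the other three.

A *network* is a multigraph with a signature $F_v$ on the half-edges at each vertex $v$. Let $J$ be the set of half-edges, $n=|J|$ and $F=\bigotimes_vF_v$. For $x\in\{0,1\}^J$, let $D(x)$ be the set of *defects*, the edges whose two halves differ. Put
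$$Z(S)=\sum_{D(x)=S}F(x),\qquad Z_k=\sum_{|S|=k}Z(S),\qquad Z^{(\lambda)}=\sum_k\lambda^kZ_k .$$
The problem $\mathrm{Holant}(\mathcal F)$ asks for $Z=Z_0$ when all $F_v$ belong to $\mathcal F$.

A *circuit* is a network with dangling half-edges, called legs. Summing over its internal edges gives a signature on the legs. To *approximate* a number means to find it within a factor $e^{\pm\varepsilon}$, where $0<\varepsilon<1$, with probability at least $3/4$.

### 1.2 Previous results

**Holant problems.** McQuillan [M] proved mixing in time polynomial in $Z_2/Z_0$ for networks of windable signatures. A parity signature of arity four is windable exactly when the *squares* $m_i^2$ satisfy the polygon inequality. This is also the condition for having a matchings circuit [M, CL].

Signatures with matchings circuits are now covered by OpenAI's FPRAS for perfect matchings [O1, LM]. OpenAI [O2] and Chen and Liu [ChL] also gave an FPRAS for common bases of two matroids.

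**The eight-vertex model.** The input is a 4-regular graph, and each edge is subdivided by the disequality $[0,1,0]$. Each original vertex has value $d$ on $0000$ and $1111$, and values $a,b,c$ on the three complementary pairs of weight two. The relevant regions are:

- DO, Baxter's disordered region: $a,b,c,d$ satisfy the polygon inequality.
- SQ: their squares satisfy it.
- dSUM: $a+d\le b+c$, $\;b+d\le a+c$ and $c+d\le a+b$.

Both SQ and dSUM are proper subsets of DO. Cai, Liu, Lu and Yu [CLLY] proved that approximation is NP-hard for positive parameters outside DO, and gave an FPRAS on $\mathrm{SQ}\cap\mathrm{dSUM}$. The reduction of Cai and Liu [CL], together with [O1], gives an FPRAS on SQ. Chen and Liu [ChL] cover the face $d=0$ of DO. To my knowledge, it remained open whether DO contains NP-hard points.

**Heisenberg models.** Consider the $N$-qubit Hamiltonian
$$H=-\sum_{i<j}\big(a_{ij}\sigma^x_i\sigma^x_j+b_{ij}\sigma^y_i\sigma^y_j+c_{ij}\sigma^z_i\sigma^z_j\big)-\sum_i\big(g_i\sigma^x_i+h_i\sigma^z_i\big),\tag{1}$$
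with $a_{ij}\ge\max(|b_{ij}|,|c_{ij}|)$, $g_i\ge0$ and $h_i\in\mathbb R$. These ferromagnets belong to the Lee–Yang family of Suzuki and Fisher [SF].

Bravyi and Gosset [BG] gave an FPRAS for the XY case $c_{ij}=g_i=0$. Chen and Liu [ChL] treat the EPR model and bipartite Quantum Max-Cut. Those two models conserve a spin component, which (1) in general does not. For the general family there are polynomial-time *quantum* algorithms for the ground energy [RT, BGLW]; see also [W] on classical ground-state computation. I know of no earlier FPRAS for the partition function of (1).

### 1.3 New results

**Definition.** A signature $F$ is *sliceable* if, for every real function $\psi$ with $\langle\psi,F\rangle=0$, it is a finite sum $F=\sum_sG_s$ of windable signatures with $\langle\psi,G_s\rangle=0$ for every $s$. Such a sum is a *$\psi$-slicing*.

**Theorem 1.**

(a) Windable signatures are sliceable, and circuits of sliceable signatures are sliceable.

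(b) A parity signature of arity four is sliceable if and only if $m_1,\dots,m_4$ satisfy the polygon inequality.

(c) The signature $[f_0,\dots,f_d]$ is sliceable if $\sum_k\binom dkf_kz^k$ has no zero with positive real part.

**Theorem 2.** Consider a network of nonzero sliceable signatures, given by rational tables or, when symmetric, by rational lists. Let $0<\lambda\le1$.

(a) The Metropolis chain of Section 3 for the weights $F(x)\lambda^{|D(x)|}$ has spectral gap at least $\lambda^4/(2n^4)$.

(b) $Z^{(\lambda)}$ can be approximated in time polynomial in the input size, $1/\lambda$ and $1/\varepsilon$.

(c) If $Z>0$ and $Z_1+Z_2\le\rho Z$ for a given $\rho\ge1$, then $Z$ can be approximated in time polynomial in the input size, $\rho$ and $1/\varepsilon$.

**Theorem 3.** For Hamiltonians (1) with rational coefficients bounded by one, and rational $\beta\ge0$, the partition function $\operatorname{tr}e^{-\beta H}$ can be approximated classically in time polynomial in the input size, $\beta$ and $1/\varepsilon$.

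Hence the ground energy can be found to inverse-polynomial additive error in randomized polynomial time. The theorem also covers the zero-field XYZ model with *arbitrary* uniform couplings on any bipartite graph. To see this, rotate all spins so that the coupling of largest modulus is along $x$. If its sign is wrong, conjugate one side of the graph by $\sigma^z$.

The next theorem assumes no bound on $Z_2/Z_0$.

**Theorem 4.** Let $\mathcal F$ be a finite set of signatures with algebraic values, each of one of the following kinds:

- a full sliceable parity signature;
- a sliceable parity signature of arity at most four;
- a symmetric signature as in Theorem 1(c).

Then $\mathrm{Holant}(\mathcal F)$ can be approximated in time $\exp(O(\log^2(n/\varepsilon)))$.

**Corollary 5.** For fixed rational parameters, the eight-vertex model has a quasi-polynomial approximation scheme on all of DO, and an FPRAS on all of dSUM. Consequently, unless NP has randomized quasi-polynomial algorithms, a point with positive parameters is NP-hard to approximate exactly when it lies outside DO.

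**Proposition 6.** There is a windable signature of arity eight that has no matchings circuit.

Theorem 4 falls short of polynomial time, so it does not subsume [O1]. Whether all of DO admits an FPRAS remains open.

**Origins of the method.** Slicing is modelled on the needle decompositions of Payne and Weinberger [PW] and of Kannan, Lovász and Simonovits [KLS]. The slices depend on the test function in a Poincaré inequality, and the algorithms never compute them. Section 5 also uses ideas from Sebő's theory of potentials [S], the hierarchical completion of [O1], and the annealing with learned weights of [JSV].

## 2. Sliceable signatures

Following [M], a signature $G$ is *windable* if there are numbers $B(x,y,M)\ge0$ such that
$$\sum_MB(x,y,M)=G(x)G(y),\qquad B(x,y,M)=B(x^S,y^S,M)\quad\text{for all }S\in M.$$
Here $M$ ranges over the partitions of $\{i:x_i\ne y_i\}$ into blocks of size one or two.

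If $G$ is a parity signature, then $B$ vanishes whenever $M$ contains a singleton, because flipping that singleton leaves the support. For a tensor product of windable signatures we always use the product of their witnesses, so every block lies within one factor.

We use three facts. The proofs in [M] are written over $\mathbb Q$ and apply unchanged over any subfield of $\mathbb R$.

- **(W1)** Circuits of windable signatures are windable [M, Lemma 16].
- **(W2)** A signature whose support has Hamming diameter at most two is windable. To see this, put all the weight on the partition with at most one block. This covers all signatures of arity at most two and all parity signatures of arity three.
- **(W3)** If the $m_i^2$ of a parity signature of arity four satisfy the polygon inequality, then it is windable. It is also a circuit of exact-one signatures $[0,1,0,\dots,0]$ and edge weights $[1,0,w]$ [M, Theorem 6 and Lemmas 15, 26; CL, Theorem 4.1].

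**Lemma 7.** Let $F=\bigotimes_vF_v$ with every $F_v$ sliceable, and let $\langle\psi,F\rangle=0$. Then $F$ is a finite sum of products $\bigotimes_vG_v$, each orthogonal to $\psi$, where $G_v$ is windable and $G_v\le F_v$.

*Proof.* Contract $\psi$ with all factors except the first. The result is orthogonal to the first factor, so we may slice that factor. This writes $F$ as a sum of products, each orthogonal to $\psi$. In each product, repeat with the second factor, and so on. ∎

A functional $\gamma$ on signatures is *superadditive* if $\gamma(G+G')\ge\gamma(G)+\gamma(G')$.

**Lemma 8 (transfer).** Let $\alpha,\beta$ be nonnegative linear functionals, and let $\gamma,\delta$ be nonnegative superadditive functionals. Let $F=\bigotimes F_v$ with every $F_v$ sliceable. Suppose that
$$\alpha(G)\beta(G)\le\gamma(G)\delta(G)$$
for all $G=\bigotimes G_v$ with $G_v\le F_v$ windable. Then the same inequality holds for $F$.

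*Proof.* We may assume $\alpha(F)\beta(F)>0$. Apply Lemma 7 with $\psi=\alpha/\alpha(F)-\beta/\beta(F)$. Each slice satisfies $\alpha(G_s)=c_s\alpha(F)$ and $\beta(G_s)=c_s\beta(F)$, where $\sum c_s=1$. By Cauchy–Schwarz,
$$\sqrt{\alpha(F)\beta(F)}=\sum_s\sqrt{\alpha(G_s)\beta(G_s)}\le\sum_s\sqrt{\gamma(G_s)\delta(G_s)}\le\sqrt{\gamma(F)\delta(F)}.\qquad∎$$

### Proof of Theorem 1

**(a)** A windable signature is its own slicing. The signature of a circuit is a linear image of $\bigotimes F_v$. Pull $\psi$ back along this map, apply Lemma 7, and use (W1).

**(b), necessity.** Let $G$ be a windable parity signature of arity four. Then $G(x)G(\bar x)$ is a sum of three terms $B(x,\bar x,M)$, one for each pairing $M$. Flipping a block bounds these terms by the products over the other three complementary pairs. Thus $m_1(G)^2\le\sum_{j>1}m_j(G)^2$, and hence $m_1(G)\le\sum_{j>1}m_j(G)$.

Now let $F$ be sliceable with $m_1(F)>0$. Slice as in Lemma 8, with $\alpha(G)=G(x)$ and $\beta(G)=G(\bar x)$. Each $m_j$ is superadditive by Cauchy–Schwarz, so
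$$m_1(F)=\sum_sm_1(G_s)\le\sum_{j>1}\sum_sm_j(G_s)\le\sum_{j>1}m_j(F).$$

**(b), sufficiency.** Let $\langle\psi,F\rangle=0$, and work on the eight strings of the relevant parity. Write $\mathbf 1_x$ for the point mass at $x$. For $\psi(x)>0>\psi(y)$ put
$$\nu_{xy}=\mathbf 1_x/\psi(x)+\mathbf 1_y/|\psi(y)| .$$
The positive and negative parts of $\psi F$ have equal mass. So $F$ is a nonnegative combination of the $\nu_{xy}$ and of point masses at zeros of $\psi$. All these pieces are orthogonal to $\psi$. By (W2) all are windable, except those of the form $\nu_{x\bar x}$.

If two different exceptional pieces occur, eliminate one using
$$\nu_{x\bar x}+\nu_{y\bar y}=\nu_{x\bar y}+\nu_{y\bar x}.$$
If none remains, we are done. Otherwise $F=F^-+t\nu_{x\bar x}$, where $t>0$ and $F^-$ has a $\psi$-slicing.

Give the pair $\{x,\bar x\}$ the index 1, and let $H_2,H_3,H_4$ be the restrictions of $F$ to the other three pairs. For $j=2,3,4$ choose $p_j,q_j\ge0$ with
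$$p_jq_j=m_j^2,\qquad p_j\psi(x)+q_j\psi(\bar x)=-\langle\psi,H_j\rangle .$$
This is possible because $p\psi(x)+q\psi(\bar x)$ takes every real value on the curve $pq=m_j^2$, $p,q\ge0$. That remains true when $m_j=0$.

The signature $G_j=p_j\mathbf 1_x+q_j\mathbf 1_{\bar x}+H_j$ is orthogonal to $\psi$. It is supported on $x,x^S,x^T,\bar x$ for some pairing $\{S,T\}$ of the coordinates. Its $2\times2$ table of values has determinant $p_jq_j-m_j^2=0$. So $G_j$ is a tensor product of two binary signatures, and is windable.

The sum $F^+=G_2+G_3+G_4$ agrees with $F$ outside $\{x,\bar x\}$ and is orthogonal to $\psi$. Hence $F^+=F+t'\nu_{x\bar x}$ for some real $t'$. By Cauchy–Schwarz and the polygon inequality,
$$F^+(x)F^+(\bar x)=\Big(\sum p_j\Big)\Big(\sum q_j\Big)\ge(m_2+m_3+m_4)^2\ge F(x)F(\bar x)>0 .$$
Therefore $t'\ge0$, and $F=(t'F^-+tF^+)/(t+t')$ has a $\psi$-slicing.

**(c)** The polynomial $p(z)=\sum\binom dkf_kz^k$ is a product of linear and quadratic factors with nonnegative coefficients. Each factor equals $\sum_xG(x)z^{|x|}$ for a signature $G$ of arity one or two. Take the tensor product of these signatures with $d-\deg p$ copies of $[1,0]$. Its average over all permutations of the variables is $[f_0,\dots,f_d]$.

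It remains to perform this averaging by a circuit. Swapping two wires with probability $t$ is a parity signature of arity four with $(m_i)=(1,1-t,t,0)$. It is sliceable by (b). For $i=1,\dots,d-1$ in turn, swap wires $i$ and $d$ with probability $1/(i+1)$. The variable on wire $d$ is now uniformly chosen. Repeating on the first $d-1$ wires produces a uniform permutation, and (a) applies. ∎

We record one more operation that preserves sliceability. For $\sigma\ge0$ and distinct legs $i,j$, it is
$$F(x)\longmapsto F(x)+\sigma F(x^{\{i,j\}}).\tag{2}$$
It is the circuit that inserts $[1,0,1,0]$ on legs $i$ and $j$ and joins the two spare half-edges through $[1,0,\sigma]$.

## 3. Rapid mixing

For a weight function $\mu$ on $\{0,1\}^J$, write $|\mu|=\sum_x\mu(x)$ and
$$\mathcal E_\mu(f)=\sum_{\{z,z'\}}\min(\mu(z),\mu(z'))\,(f(z)-f(z'))^2 .$$
The sum is over unordered pairs at Hamming distance one or two. For fixed $f$, this expression is superadditive in $\mu$.

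The *Metropolis chain* proposes each flip of one or two coordinates with probability $1/(2n^2)$. It accepts with probability $\min(1,\mu(z')/\mu(z))$. The chain is lazy and reversible, and its Dirichlet form is $\mathcal E_\mu(f)/(2n^2|\mu|)$.

The next lemma is the canonical-path argument of [JS, M]. Fix an order on the blocks of every partition $M$, depending only on $M$. Given $(x,y,M)$, let $x_t,y_t$ be obtained from $x,y$ by flipping the first $t$ blocks.

**Lemma 9.** Let $G$ be windable, let $\omega>0$ be a function, and put $\mu=G\omega$. Let $\Omega\subseteq\{0,1\}^J$. Suppose that
$$\omega(x)\omega(y)\le K\,\omega(x_t)\omega(y_t)$$
for all $t$, whenever $x,y\in\Omega$ and $B(x,y,M)>0$. Then for every $f$,
$$\sum_{\{x,y\}\subseteq\Omega}\mu(x)\mu(y)(f(x)-f(y))^2\le n^2K|\mu|\,\mathcal E_\mu(f).$$

*Proof.* Send flow $B(x,y,M)\omega(x)\omega(y)$ along the path $x=x_0,x_1,\dots,y$. The total flow from $x$ to $y$ is $\mu(x)\mu(y)$.

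For fixed $t$, the map $(x,y,M)\mapsto(x_t,y_t,M)$ is injective and preserves $B$. So the flow that is at $z$ at time $t$ is at most
$$K\sum_{w,M}B(z,w,M)\omega(z)\omega(w)=K\mu(z)|\mu|.$$
Applying this at both ends of a step $(z,z')$ bounds its total load by $nK|\mu|\min(\mu(z),\mu(z'))$. Paths have length at most $n$, so Cauchy–Schwarz along each path finishes the proof. ∎

For a partition $M$ of $U\subseteq J$, the *link graph* has the blocks of $M$ as its vertices. Its edges are the network edges with both halves in $U$. Its components are paths and cycles.

### Proof of Theorem 2

**(a)** Put $\omega(x)=\lambda^{|D(x)|}$. Order the blocks of $M$ component by component, and consecutively within each component. We claim that
$$|D(x_t)|+|D(y_t)|\le|D(x)|+|D(y)|+4 .$$
An edge with no half in $U$ is unaffected. An edge with one half in $U$ is always a defect in exactly one of $x_t,y_t$. An edge with both halves in $U$ changes status only while exactly one half has been flipped. At any time there are at most two such edges, which proves the claim.

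So Lemma 9 applies with $K=\lambda^{-4}$ and $\Omega=\{0,1\}^J$. For windable $G$ it gives
$$\langle f\omega,G\rangle=0\quad\Longrightarrow\quad\langle f^2\omega,G\rangle\le n^2\lambda^{-4}\,\mathcal E_{G\omega}(f).\tag{3}$$

Now let $f$ have mean zero under $F\omega$, and slice $F$ with $\psi=f\omega$. Inequality (3) holds for every slice. Its left side is additive in $G$ and its right side is superadditive, so it holds for $F$. This is the claimed gap.

**(b)** A state of positive weight can be chosen vertex by vertex. The logarithm of its inverse stationary probability is polynomially bounded, so (a) gives an efficient sampler.

We know $Z^{(1)}=\prod_v\sum_xF_v(x)$ exactly. If $1-1/n\le\lambda''/\lambda'\le1$, then $Z^{(\lambda'')}/Z^{(\lambda')}$ is the expectation at parameter $\lambda'$ of $(\lambda''/\lambda')^{|D|}$. This variable lies in $[\tfrac12,1]$. Estimate and multiply $O(n\log(2/\lambda))$ such ratios.

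**(c)** Put $Z_{-1}=0$. We claim that for $k\ge1$,
$$Z_0Z_k\le(Z_1+Z_2)(Z_{k-1}+Z_{k-2}).$$
By Lemma 8 it suffices to prove this for windable signatures.

Take $(x,y,M)$ where $x$ has no defects and $y$ has $k$. The defects of $y$ are exactly the edges with one half in $U$. The first such half-edge lies in an end block of a path of the link graph. Flip all blocks of this path in both $x$ and $y$. This moves one or two defects from $y$ to $x$. The map preserves $B$, and it is injective because the path depends only on $M$. Summing proves the claim.

Induction now gives $Z_k\le(2\rho)^kZ$. For $\lambda=\varepsilon/(8\rho)$ it follows that $Z\le Z^{(\lambda)}\le e^{\varepsilon/2}Z$. Apply (b). ∎

## 4. Heisenberg ferromagnets: proof of Theorem 3

As in [BG], we discretize imaginary time. Absorb $\beta$ into $H$, and let $\Lambda$ be $N$ plus the sum of the absolute values of the coefficients. Write $-H=\sum_rH_r$, with one term for each pair of qubits and one for each qubit. Let $L\ge\Lambda$ be an integer and put $\tau=1/(2L)$.

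Regard each matrix $I+\tau H_r$ as a signature on its input and output bits. A one-qubit gate is a nonnegative binary signature, so it is windable. A two-qubit gate is
$$\begin{pmatrix}1+\tau c&0&0&\tau(a-b)\\0&1-\tau c&\tau(a+b)&0\\0&\tau(a+b)&1-\tau c&0\\\tau(a-b)&0&0&1+\tau c\end{pmatrix}.$$
This is a nonnegative parity signature. Its numbers $m_i$ are $1\pm\tau c$ and $\tau(a\pm b)$, and the largest is $1+\tau|c|$. The polygon inequality therefore says exactly that $|c|\le a$. By Theorem 1(b), the gate is sliceable.

Form a network by applying all gates in order and then in reverse order, repeating this $L$ times, and closing the wires into a trace. Put $\lambda=\tau^2$. Giving defects weight $\lambda$ replaces each wire by the positive definite matrix $I+\lambda\sigma^x$.

Absorb a square root of this matrix into the gate at each end of the wire. The gates become real symmetric matrices $I+\tau H_r+O(\tau^2)$, with errors measured in operator norm. Let $A$ be their product in order. There are at most $\Lambda^2$ factors and $\sum\|H_r\|\le\Lambda$, so
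$$Z^{(\lambda)}=\operatorname{tr}(AA^{\mathsf T})^L,\qquad AA^{\mathsf T}=I-2\tau H+O(\tau^2\Lambda^2).$$

Take $L=\lceil C\Lambda^2/\varepsilon\rceil$ for a large absolute constant $C$, and let $E_k$ be the eigenvalues of $H$. By Weyl's inequality, the eigenvalues of the symmetric matrix $AA^{\mathsf T}$ are $\exp(-2\tau E_k+O(\tau^2\Lambda^2))$. Hence
$$Z^{(\lambda)}=e^{O(\tau\Lambda^2)}\operatorname{tr}e^{-H},$$
and the error in the exponent is at most $\varepsilon/2$. Both the network size and $1/\lambda$ are polynomial, so Theorem 2(b) applies. ∎

## 5. Removing the bound on near-assignments

In general $Z_2/Z_0$ can be exponentially large. We will identify pairs of defects that are never too heavy. We then show that every cycle can be unwound using only logarithmically many such pairs at a time.

**Proposition 10.** For networks of full sliceable parity signatures with ratios at most an integer $R$, the value $Z$ can be approximated in time $(nR/\varepsilon)^{O(\log n)}$ times a polynomial in the input size.

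We may assume that the network is connected. Call two edges *adjacent* if they share a vertex. Flipping one half of each at that vertex gives
$$Z(S\triangle\{e,e'\})\le R\,Z(S)\qquad\text{for distinct adjacent }e,e'.\tag{4}$$
It follows that $Z(S)>0$ exactly for the sets $S$ of one size parity. If that parity is odd, the answer is zero.

Otherwise, fix an edge $r$ and flip one of its half-edges inside the vertex signature. In the new network $Z(S)>0$ exactly for odd $|S|$, and the desired value is $Z(\{r\})$. We work with this network and estimate all the numbers $z_e=Z(\{e\})$.

### 5.1 Three defects

For a function $W$ on sets of edges, abbreviate $W(a)=W(\{a\})$ and $W(abc)=W(\{a\}\triangle\{b\}\triangle\{c\})$.

**Lemma 11.** Let $W$ be a sliceable signature indexed by the edges. Suppose it is positive exactly on the odd sets and satisfies (4). Let $u=u_0,\dots,u_s=v$ be distinct, successively adjacent edges with $W(u_i)\ge\theta>0$. Then for every edge $e$,
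$$W(euv)\le n^2R\,\frac{W(u)W(v)}{\theta^2}\,W(e).$$

*Proof.* For any edges $a,b,c,d$,
$$\sqrt{W(d)W(abc)}\le\sqrt{W(a)W(bcd)}+\sqrt{W(b)W(acd)}+\sqrt{W(c)W(abd)}.$$
For distinct edges, this is Theorem 1(b) after pinning the other coordinates to zero. If two edges coincide, the left side equals one of the terms on the right.

Take $(a,b,c,d)=(e,u,u_{i+1},u_i)$. By (4), each of the first two terms on the right is at most $\xi=\sqrt{RW(e)W(u)}$. Put $\phi_i=\sqrt{W(euu_i)/W(u_i)}$. Dividing by $\sqrt{W(u_i)W(u_{i+1})}$ gives
$$\phi_{i+1}\le\phi_i+2\xi/\theta .$$
Also $\phi_0=\sqrt{W(e)/W(u)}\le\xi/\theta$. Since $2s+1\le n$, we obtain $\phi_s\le n\xi/\theta$, which is the claim. ∎

### 5.2 Close pairs

Suppose we know estimates $\tilde z_e$ within a factor 4 of $z_e$ for all $e$. Put $Q=16R$ and define the *height* $h(e)=\lfloor\log_Q\tilde z_e\rfloor$. Adjacent edges differ in height by at most one, and
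$$Q^{h(e)}/4\le z_e\le4Q^{h(e)+1}.$$

Call two distinct edges *close* if either of the following holds:

- they are adjacent;
- they have the same height $h$ and are joined by a sequence of successively adjacent edges of heights at least $h$.

For an even set $S$ of edges, let $\ell(S)$ be the least number of close pairs whose symmetric difference is $S$. This is a minimum $T$-join problem, so it is solvable in polynomial time [EJ].

Fix $0<\eta\le1$, and put $C_0=n^2R(32Q)^2$ and $\kappa=\eta/(C_0n^2)$.

**Lemma 12.** For every edge $e$,
$$\sum_{|S|\text{ even}}\kappa^{\ell(S)}Z(S\triangle\{e\})\le(1+\eta)z_e .$$

*Proof.* List the close pairs as $p_1,\dots,p_q$, where $q\le n^2/8$. Define
$$W_0(S)=Z(S),\qquad W_j(S)=W_{j-1}(S)+\kappa W_{j-1}(S\triangle p_j).$$
The function $W_0$ is the signature of the circuit that subdivides each edge by $[1,0,1,0]$, leaving the third half-edge dangling. By Theorem 1(a) and (2), every $W_j$ is sliceable. Every $W_j$ also inherits (4).

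We show by induction on $j$ that, for all $e$,
$$z_e\le W_j(e)\le(1+\kappa C_0)^jz_e.$$
The right side is at most $(1+\eta)z_e\le2z_e$. For the induction step it suffices to prove
$$W_{j-1}(p_j\triangle\{e\})\le C_0W_{j-1}(e).$$
For an adjacent pair this follows from (4). For a pair at height $h$, apply Lemma 11 with $\theta=Q^h/4$, using $W_{j-1}(u),W_{j-1}(v)\le8Q^{h+1}$.

Finally, the expansion of $W_q(e)$ contains every term of the sum in the statement. ∎

Consider a sequence of edges $e_0,\dots,e_s$ in which successive edges are adjacent or equal. For a set of steps $P\subseteq\{1,\dots,s\}$, let $\partial P$ be the symmetric difference of the sets $\{e_{i-1}\}\triangle\{e_i\}$ over $i\in P$. Call the sequence an *excursion* if both its ends have its minimum height. The ends of an excursion are equal or close.

**Lemma 13.** The $s\ge1$ steps of an excursion can be ordered so that every initial segment $P$ satisfies $\ell(\partial P)\le2+\log_2s$.

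*Proof.* Use induction on $s$. For $s\le2$ any order works.

Suppose an interior edge has minimum height. Split there into two excursions. Process the longer one first and then the shorter one, each in its inductive order. The completed excursion contributes at most one close pair, and the shorter one has at most $s/2$ steps. The bound follows.

Otherwise $e_1$ and $e_{s-1}$ both have height $h(e_0)+1$, so $e_1,\dots,e_{s-1}$ is an excursion. Process it, then step $1$, then step $s$. The last two initial segments need at most two close pairs. ∎

### 5.3 Sampling from a warm start

Fix an edge $e$. Let $\Omega_e=\{x:D(x)=\{e\}\}$, and let $\pi_e$ be $F$ normalized on $\Omega_e$. On the support of $F$ put
$$\omega(x)=\kappa^{\ell(D(x)\triangle\{e\})},\qquad\mu=F\omega,\qquad\pi=\mu/|\mu|,$$
and set $\omega=1$ elsewhere. Lemma 12 gives $|\mu|\le(1+\eta)z_e$. In particular $\pi(\Omega_e)\ge1-\eta$.

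**Lemma 14.** Start the Metropolis chain for $\mu$ from a distribution of density at most 4 with respect to $\pi$. After $(nR/\eta)^{O(\log n)}$ steps, its distribution is within $5\eta$ of $\pi_e$ in total variation.

*Proof.* Let $G=\bigotimes G_v$ with $G_v\le F_v$ windable. Suppose $x,y\in\Omega_e$ and $B(x,y,M)>0$. Then $x$ and $y$ differ on a union of whole edges, and each block of $M$ is a pair of half-edges at one vertex. So the link graph consists of cycles.

Starting from an edge of minimum height, each cycle is an excursion whose steps are its blocks. Process the cycles one at a time, each in the order of Lemma 13. Flipping a set $P$ of steps changes the defect set by $\partial P$, and a completed cycle leaves it unchanged. Thus Lemma 9 applies with $\Omega=\Omega_e$ and $K=\kappa^{-2(2+\log_2n)}$.

For the indicator of any set $A$, writing $G(A)=\sum_{x\in A}G(x)$, we obtain
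$$G(\Omega_e\cap A)\,G(\Omega_e\setminus A)\le n^2K\,|G\omega|\,\mathcal E_{G\omega}(\mathbf 1_A).$$
By Lemma 8 this also holds for $F$. Apply it to the level sets of a function $f$ and integrate:
$$\sum_{\{x,y\}\subseteq\Omega_e}F(x)F(y)|f(x)-f(y)|\le n^2K|\mu|\sum_{\{z,z'\}}\min(\mu(z),\mu(z'))|f(z)-f(z')|.$$

The left side is at least $\frac12z_e^2\,\mathbb E_{\pi_e}|f-\mathbb E_{\pi_e}f|$. Let $\mathcal D$ be the Dirichlet form of the chain. By Cauchy–Schwarz, the last sum on the right is at most $2n^2|\mu|\sqrt{\mathcal D(f)}$. Since $|\mu|\le2z_e$,
$$\mathbb E_{\pi_e}|f-\mathbb E_{\pi_e}f|\le16n^4K\sqrt{\mathcal D(f)}.\tag{5}$$

Let $f_t\le4$ be the density after $t$ steps. The spectrum of the chain lies in $[0,1]$, and $\mathbb E_\pi f_0^2\le4$. Hence
$$\mathcal D(f_t)\le4\max_{0\le s\le1}(1-s)s^{2t}\le2/t.$$
For $t\ge512n^8K^2/\eta^2$, the right side of (5) is at most $\eta$. The chain has mass at most $4\eta$ outside $\Omega_e$. Its $\ell^1$ distance from $\pi_e$ is therefore at most $4\eta+\eta+4\eta$. ∎

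### 5.4 Proof of Proposition 10

At each vertex, order the half-edges and apply (2) with parameter $\sigma$ to every consecutive pair. The resulting signatures are full and sliceable, with ratios at most $R$. At $\sigma=0$ they are the original signatures. At $\sigma=1$ they are constant on their supports.

At a vertex of degree $d$, the logarithmic derivative in $\sigma$ of each nonzero value lies in $[0,(d-1)R]$. Put $T=2nR$, and let $F^j$ be the product signature at $\sigma=1-j/T$. On the common support,
$$\tfrac12\le F^{j+1}/F^j\le1 .$$
Write $z^j_e$ and $\pi^j_e$ for the quantities at stage $j$. At stage 0, linear algebra over $\mathbb F_2$ computes $z_e^0$ and samples from $\pi^0_e$ exactly.

Put $\eta=\varepsilon/(100T^2)$. Define the heights at stage $j\ge1$ from our estimates of the $z^{j-1}_e$. If those estimates are within a factor 2, they are within a factor 4 of the $z_e^j$, as Section 5.2 requires.

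The distribution $\pi_e^{j-1}$ then has density at most 4 with respect to the stationary law of the stage-$j$ chain. By Lemma 14, passing a fresh stage-0 sample through the chains of stages $1,\dots,j$ gives a sample within $5j\eta$ of $\pi^j_e$.

Use such samples to estimate
$$z_e^{j+1}/z_e^j=\mathbb E_{\pi^j_e}\big[F^{j+1}/F^j\big].$$
The bias is at most $\varepsilon/(40T)$. By Hoeffding's inequality, $O(T^2\varepsilon^{-2}\log(nT))$ fresh samples give relative error at most $\varepsilon/(10T)$, except with probability $1/(4nT)$.

By induction and a union bound, all these estimates succeed with probability at least $3/4$. Their running products then stay within $e^{\pm\varepsilon/2}$ of the $z_e^j$, which supplies the factor 2 needed at each stage. Output the estimate of $z^T_r$. ∎

### 5.5 Proof of Theorem 4

All numbers below lie in a fixed real number field. Arithmetic is therefore exact, and transition probabilities can be simulated with exponentially small error. We amplify the success probability of subroutines by taking medians.

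**Reduction to one kind of non-full signature.** Call a signature *ice-type* if it is sliceable, has arity four, and is positive exactly on the six strings of weight two. We first reduce to networks of full and ice-type signatures.

A signature from Theorem 1(c) is a circuit of sliceable parity signatures of arity four and signatures of arity at most two. Give each of the latter an extra leg that records the parity of its inputs. The total parity of all these new legs is the same in every assignment of nonzero weight. We may therefore join them by a parity constraint, built from full signatures of arity at most three.

It remains to treat a sliceable parity signature $F$ of arity at most four that is not full. Pad it to arity four with pinned legs. Some $m_i$ vanishes, and there are two cases.

1. *At least two $m_i$ vanish.* The other two are then equal, so (W3) applies. Edge weights are full or are products of pins. Exact-one signatures of arity one or two are full. Larger ones are built from arity-three ones joined by disequalities. The arity-three one is the ice-type signature $[0,0,1,0,0]$ with a leg pinned to 1.

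2. *Exactly one $m_i$ vanishes.* After attaching disequalities to some legs, $F$ is positive on weight two and $F(1111)=0$. Let $F'$ be its restriction to weight two, which is ice-type. We recover $F$ by attaching to the first two legs of $F'$ the signature
$$A(x,y)=\mathbf 1[x=y]+\frac{F(0000)}{F(1100)}\,\mathbf 1[x=00,\ y=11],\qquad x,y\in\{0,1\}^2 .$$
This has $(m_i)=(1,1,0,0)$, so it falls under case 1.

**Filling in the zeros.** Fix a small $\delta>0$. Give each ice-type vertex an integer $\theta_v$, and set its values at $1111$ and $0000$ to $\delta\,16^{\theta_v}$ and $\delta\,16^{-\theta_v}$. Call the resulting Holant value $Y_\theta$. Clearly $Y_\theta\ge Z$.

At $\theta_v=0$ the new signature is full with ratio $O(1/\delta)$, and it is sliceable by Theorem 1(b). A general $\theta_v$ multiplies it by $4^{\theta_v(|x|-2)}$. Up to a known scalar, this is achieved by placing $|\theta_v|$ copies of $[1,0,4^{\pm1}]$ on each leg. So Proposition 10 approximates $Y_\theta$. If $Y_\theta=0$, output zero.

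Let $a_v$ and $b_v$ be the contributions to $Y_\theta$ in which $v$ sees $1111$ and $0000$, respectively. The rest of the network is a sliceable parity signature $G$ on the four half-edges of $v$. By Theorem 1(b),
$$\sqrt{a_vb_v}=\delta\sqrt{G(1111)G(0000)}\le\frac\delta2\sum_{|y|=2}G(y)\le C\delta Y_\theta ,$$
where $C\ge1$ depends only on $\mathcal F$.

Suppose $a_v>8C\delta Y_\theta$. Then $b_v<a_v/64$, and decreasing $\theta_v$ by one changes $Y_\theta$ by
$$-\tfrac{15}{16}a_v+15b_v<-\tfrac12a_v<-4C\delta Y_\theta .$$
The case $b_v>8C\delta Y_\theta$ is symmetric.

Start at $\theta=0$. Estimate $Y_\theta$, and its value after each change of one $\theta_v$ by $\pm1$, within a factor $e^{\pm C\delta/4}$. Make a change whenever the estimated ratio is at most $1-2C\delta$. Each change multiplies the true value by at most $1-C\delta$.

If no change is available, then $a_v,b_v\le8C\delta Y_\theta$ for all $v$. A union bound gives
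$$(1-16Cn\delta)Y_\theta\le Z\le Y_\theta .$$
For $\delta$ a sufficiently small multiple of $\varepsilon/n$, the current estimate is the required answer.

Initially $Y_\theta\le e^{O(n)}$, and a nonzero $Z$ is at least $e^{-O(n)}$. So if the search has not stopped after $O(n/\delta)$ changes, we may output zero. Altogether we make polynomially many calls to Proposition 10, with size, ratio and inverse accuracy polynomial in $n/\varepsilon$. ∎

## 6. The remaining statements

### Proof of Corollary 5

The eight-vertex signature has $(m_i)=(a,b,c,d)$, so it is sliceable exactly on DO. Theorem 4 gives the quasi-polynomial scheme. Hardness outside DO is the result of [CLLY] quoted in Section 1.2.

For dSUM, apply the holographic transformation $\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\i&-i\end{smallmatrix}\right)$, as in [CL, Lemma 3.1]. It turns the disequalities into equalities. The vertex signature becomes a parity signature whose values are one half of
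$$a+b+c+d,\qquad-a+b+c-d,\qquad a-b+c-d,\qquad a+b-c-d .$$
All four are nonnegative on dSUM. The first is the value at $0000$, so $Z>0$ unless all parameters vanish.

A defect interchanges disequality and equality on an original edge. The transformation sends equality to $\operatorname{diag}(1,-1)$. Thus $Z(S)$ is a signed version of the nonnegative sum defining $Z$, and so $Z(S)\le Z$. Theorem 2(c) applies with $\rho=n^2$. ∎

### Proof of Proposition 6

Split eight variables into two groups of four. Let $F$ be supported on the strings of weight two. Give it value 7 when both ones lie in the same group, and value 5 otherwise.

A windability witness can be chosen separately for each set of differing coordinates and each setting of the other coordinates [M, Section 3.3]. Differences of size at most two are handled as in (W2). For a difference of size four, the relevant restriction of $F$ has $(m_i^2)$ equal to
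$$(0,49,25,25),\qquad(0,35,35,35)\qquad\text{or}\qquad(0,49,49,49).$$
Each satisfies the polygon inequality, so $F$ is windable by (W3).

Suppose $F$ had a matchings circuit, with vertex fugacities $\lambda_v\ge0$. Then $p(z)=\sum_xF(x)z^x$ would be its monomer–dimer partition function, with monomer weights $\lambda_v+\sum_{i\text{ at }v}z_i$.

The Heilmann–Lieb theorem [HL] says that such a partition function is nonzero when all monomer weights have positive real part. Add a small positive constant to each monomer weight and let it tend to zero. By Hurwitz's theorem, the nonzero polynomial $p$ has no zero with all $\operatorname{Re}z_i>0$.

Setting the two groups of variables to $s$ and $t$ gives $42s^2+80st+42t^2$. This vanishes at $s=e^{i\varphi/2}$ and $t=e^{-i\varphi/2}$, where $\cos\varphi=-20/21$ and $0<\varphi<\pi$. Both numbers have positive real part, a contradiction. ∎
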